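\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{propB}{Proposition B}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{constr}[thm]{Construction}
\def\Q{\mathbb Q}
\def\Z{\mathbb Z}
\def\C{\mathbb C}
\def\OO{\mathcal O}
\def\EE{\mathcal E}
\def\II{\mathcal I}
\def\h{\mathfrak h}
\def\bv{\mathbf v}
\def\bd{\mathbf d}
\def\CH{\operatorname{CH}}
\def\NS{\operatorname{NS}}
\def\ch{\operatorname{ch}}
\def\td{\operatorname{td}}
\def\Res{\operatorname{Res}}
\def\Hom{\operatorname{Hom}}
\def\RHom{\operatorname{RHom}}
\def\Ext{\operatorname{Ext}}
\def\Stab{\operatorname{Stab}^\dagger}
\def\<{\langle}
\def\>{\rangle}
\def\phi{\varphi}
\def\symn{{\mathfrak S}_n}

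\begin{document}
\title[Orbifold motives for moduli of sheaves]
{Orbifold motives for moduli of sheaves on K3 surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $S$ be a projective $K3$ surface and $M$ a moduli space of stable
sheaves or complexes on $S$, of dimension $2n\ge4$, with primitive Mukai
vector and generic stability condition. We prove that the rational Chow
motive of $M$ is isomorphic, as an algebra, to the orbifold motive of
$[S^n/\symn]$ with the signs introduced by Fantechi and G\"ottsche. For the
Hilbert scheme we recover their isomorphism in cohomology. It follows that
$M$ has a multiplicative Chow--K\"unneth decomposition and satisfies
Beauville's weak splitting conjecture.
\end{abstract}
\maketitle

\section*{Introduction}

Let $S$ be a projective surface with trivial canonical class. Using the work
of Lehn and Sorger \cite{LS}, Fantechi and G\"ottsche \cite[Thm.~3.10]{FG}
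constructed a ring isomorphism
$$\Psi:H^*_{so}([S^n/\symn])\longrightarrow H^*(S^{[n]},\Q).$$
Here the left hand side is the orbifold cohomology of Chen and Ruan
\cite{CR}, with a change of signs in the product; see also Uribe \cite{U}.

This theorem has since been extended in two ways. Li and Qin \cite{LQ} for
simply connected surfaces, and Nesterov \cite{Ne} in general, removed the
assumption on the canonical class, at the price of quantum corrections. Fu,
Tian and Vial \cite{FTV}, \cite{FT} replaced cohomology by the Chow motive,
for abelian and $K3$ surfaces. In all these results the orbifold is compared
with a resolution of its coarse space.

If $S$ is a $K3$ surface, then $S^{[n]}$ is just one of the $2n$-dimensional
moduli spaces $M$ of stable sheaves or complexes on $S$. In general $M$ is
not birational to a symmetric product. It is however a deformation of
$S^{[n]}$ (\cite{Y}, \cite{BM1}), and Markman \cite{M2} used deformations to
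show that an explicit Chern class gives an isomorphism of cohomology rings;
see also Oberdieck \cite{O}. Such arguments do not control rational
equivalence. B\"ulles \cite{Bu} showed that the Chow motive of $M$ is a
summand of a sum of twisted motives of powers of $S$. The case where $M$ is
birational to $S^{[n]}$ is covered by Rie\ss\ \cite{R}, and the case $n=1$ by
Huybrechts \cite{Hu} and Fu and Vial \cite{FV}. The closest result known to
us is due to Maulik, Shen and Yin \cite{MSY}. They identify the
\emph{homological} motives of $M$ and $S^{[n]}$ as algebras. They pass to
Chow motives if $S$ has Picard rank one, assuming the Franchetta property
for powers of $K3$ surfaces.

We prove the statement for Chow motives with no condition on $S$ and no
conjectural input. By Theorem \ref{main}, \emph{for every projective $K3$
surface $S$, every primitive Mukai vector $v$ with $v^2=2n-2>0$ and every
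generic stability condition $\sigma$ in Bridgeland's distinguished
component, there is an isomorphism}
$$\h_{so}([S^n/\symn])\simeq\h(M_\sigma(v))$$
\emph{of algebras in rational Chow motives, compatible with the duality
pairings.} Thus the formulas of \cite{FG} compute the whole Chow ring of
every such moduli space. As far as we know, even the additive statement is
new.

In section 1 we reduce the theorem to an equality between integrals of
tautological classes, with values in the Chow groups of the powers of $S$.
This rests on Markman's formula for the diagonal \cite{M1}, \cite{MZ}. In
section 2 we treat the Hilbert scheme, starting from the recursion of
Ellingsrud, G\"ottsche and Lehn \cite{EGL}. The main point is a residue
formula which removes a point of multiplicity $r$. Its proof is a commutator
computation of the kind familiar from lattice vertex algebras.

In section 3 we show that the integrals do not depend on the stability
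condition, and that Hecke modifications of sheaves of rank $r$ obey the very
same residue formula. We use the description of Hecke correspondences as
projectivizations in two ways, as in Negu\c t \cite{Ng}. In section 4 a
rational isometry of the Mukai lattice turns one formula into the other.
The appendix contains the $K$-theoretic wall-crossing statement that we
need, which we deduce from Halpern-Leistner's localization theorem.

We do not treat twisted sheaves or arbitrary projective deformations of
$S^{[n]}$; see Remark \ref{limits}.

\section{Integrals of tautological classes}

\subsection*{Notation and conventions}
We work over $\C$. Chow groups and motives have rational coefficients, and
$S$ is a projective $K3$ surface. Pushforward along a smooth projective
factor $X$ is written $\int_X$. For complexes on $X\times S$, the symbol
$\RHom$ is taken relative to $X$.

For $x\in\CH(X)$ let $x^{[j]}$ be the component of codimension $j$, and
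$x^\vee:=\sum(-1)^jx^{[j]}$. If $x^{[0]}=r\in\Z$, let $c_i(x)$ be the Chern
classes computed from $x$ viewed as a Chern character, and put
$c_z(x):=\sum_i c_i(x)z^{r-i}$. Then $c_z(x+x')=c_z(x)c_z(x')$. We write
$\Res_z$ for the coefficient of $z^{-1}$.

An \emph{algebra of dimension $d$} is a commutative unital algebra $A$ in
Chow motives, with a degree map $\int_A:A\to\Q(-d)$ which induces a perfect
pairing. Let $\Delta_A\in\CH^d(A\otimes A)$ be the inverse of the pairing. We
write $\CH(A\times T)$ for $\CH(A\otimes\h(T))$. Isomorphisms of algebras are
required to respect the degree maps.

\subsection*{The Beauville--Voisin ring}
Fix a point $x_0$ on a rational curve in $S$, and let $o\in\CH^2(S)$ be its
class. We view $N:=\Z\oplus\NS(S)\oplus\Z o$ inside $\CH(S)$, with the Mukai
form $(r,\ell,s)^2=\ell^2-2rs$. Let $R(S^k)\subset\CH(S^k)$ be the subalgebra
generated by the pullbacks of $N$ and of the diagonal $\Delta$. Put
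$$\tau:=\Delta-o\times1-1\times o-\sum_i d_i\times d^i,$$
where $(d_i)$ and $(d^i)$ are dual bases of $\NS(S)_\Q$. This is a symmetric
projector.

We recall the results of Beauville and Voisin \cite{BV}. A product of two
divisors is a multiple of $o$, and $c_2(S)=24o$. For a divisor $d$ one has
$\Delta_*d=d\times o+o\times d$. The small diagonal of $S^3$ is a combination
of the classes $\Delta_{ij}o_k$ and $o_io_j$. It follows that $R(S^k)$ is
spanned by exterior products of copies of $\tau$ and elements of $N$. In
particular these rings are stable under pushforward along projections. It
also follows that $\tau\cdot(d\times1)=\tau\cdot(o\times1)=0$.

\begin{defn}
For $X$ smooth, projective and connected, we have
$$\CH(X\times S^k)=\bigoplus_{I\subset\{1,\ldots,k\}}
\CH(X\times S^I)^{tr}\otimes N^{\otimes(k-|I|)},$$
where $tr$ denotes the image of $\tau^{\otimes I}$. We give
$\CH^c(X\times S^I)^{tr}\otimes N^{\otimes(k-|I|)}$ the \emph{weight} $c-|I|$.
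\end{defn}

\begin{rem}\label{weights}
The ring $R(S^k)$ is of weight $0$. Weights add under exterior products over
$X$, and $\int_X$ lowers them by $\dim X$. A correspondence in $\CH(S^2)$ of
weight $e$ raises them by $e$. The projector $\tau$ kills all classes of
codimension at most one. Hence $\CH(X\times S)$ and $\CH(S^2)$ have no
negative weights, and their parts of weight $0$ are $N_\Q$ and
$N_\Q^{\otimes2}\oplus\CH^2(S^2)^{tr}$ respectively.
\end{rem}

We extend the Mukai form to $\CH(X\times S)$ by
$\<x,x'\>:=-\int_Sx^\vee x'\in\CH(X)$. The group
$G:=O(N_\Q)\times\{\pm1\}$ acts on $\CH(X\times S)$, the first factor on $N$
and the second on the transcendental summand. This action is given by
correspondences in $R(S^2)$ and preserves the form. We identify $O(N_\Q)$
with $O(N_\Q)\times\{1\}$.

\subsection*{Families and descendents}

\begin{defn}
A \emph{family of type} $v\in N_\Q$ over $X$ is a class
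$\bv\in\CH(X\times S)$ whose part of weight $0$ is $v$. For $u\in N_\Q$ with
$\<u,v\>\ne0$, its \emph{normalization} is
$$\bv^u:=\exp\big(-\<u,\bv\>^{[1]}/\<u,v\>\big)\,\bv.$$
\end{defn}

The normalization does not change if $\bv$ is multiplied by $e^\lambda$ with
$\lambda\in\CH^1(X)$. In particular $(\bv^u)^{u'}=\bv^{u'}$.

\begin{defn}
A \emph{descendent} $f$ is a finite sum of expressions
$$\bv\longmapsto\int_{S^l}\alpha\cdot\prod_{i=1}^l pr_i^*\bv^{[j_i]}
\in\CH(X\times S^k),\qquad\alpha\in\CH(S^l\times S^k).$$
It is \emph{tautological} if the classes $\alpha$ lie in $R(S^{l+k})$. An
\emph{invariant descendent of type $v$} is one of the form
$\bv\mapsto f(\bv^u)$, on families of type $v$. The \emph{functional} of a
family $\bv$ of type $v$ is the map $\Phi:f\mapsto\int_Xf(\bv)$ on invariant
descendents. The \emph{basic integrals} of $\bv$ are the classes
$$\int_X\prod_{i=1}^kpr_i^*\bv^{[j_i]}\in\CH(S^k).$$
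\end{defn}

Descendents, and also tautological descendents, are closed under products,
substitution and integration over factors $S$. For any one choice of $u$,
knowing $\Phi$ is the same as knowing the basic integrals of $\bv^u$. Here we
may use the components of given weight instead of those of given
codimension, since each kind is a tautological descendent of the other. For
$\gamma\in G$ we put $(\gamma\Phi)(f):=\Phi(f\circ\gamma)$. This is the
functional of $\gamma\bv$.

Let $v\in N$ be primitive with $v^2=2n-2>0$. Let $\sigma$ be a $v$-generic
point of the distinguished component $\Stab(S)$ of the space of stability
conditions \cite{Br}. Then $M=M_\sigma(v)$ is a smooth projective variety,
deformation equivalent to $S^{[n]}$. Moduli spaces of Gieseker stable sheaves
for a generic polarization are of this form. See \cite{Y}, \cite{BM1} for
these facts.

\begin{constr}\label{mukai}
If there is a universal complex $\EE$ on $M\times S$, put
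$\bv_M:=\ch(\EE)\sqrt{\td_S}$. In general $\EE$ is twisted by a Brauer class
on $M$. Choose $U\in K_0(S)$ with Mukai vector $u\in N\subset\CH(S)$ such
that $d:=-\<u,v\>>0$. If $\psi^d$ is the Adams operation, the class
\begin{equation}\label{adams}
\psi^d(\EE)\otimes\det\RHom(U,\EE)^{-1}
\end{equation}
is untwisted. We define $\bv_M^u$ by dividing the $j$-th component of its
Chern character by $d^j$, and multiplying the sum by $\sqrt{\td_S}$. On a
Brauer--Severi scheme over $M$ which untwists $\EE$, this is the
normalization of $\ch(\EE)\sqrt{\td_S}$. Pullback to such a scheme is
injective on Chow groups. We can therefore compute with normalized classes
as if $\EE$ were untwisted.
\end{constr}

By Riemann--Roch, $\ch(T_M)=2+\<\bv_M,\bv_M\>$. For the Hilbert scheme we
write $v_n:=(1,0,1-n)$ and $\bv_n:=\ch(\II)\sqrt{\td_S}$, where $\II$ is the
universal ideal sheaf. Note that $\bv_n^o=\bv_n$.

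\subsection*{From integrals to isomorphisms}
For $\bv\in\CH(A\times S)$ and $\bv'\in\CH(A'\times S)$, pull both classes
back to $(A\otimes A')\times S$ and put
$$K(\bv,\bv'):=c_{2n}(\<\bv,\bv'\>)\in\CH^{2n}(A\otimes A').$$

\begin{lem}[Markman \cite{M1}]\label{diag}
$K(\bv_M^u,\bv_M^u)=\Delta_M$.
\end{lem}
\begin{proof}
If $E,E'\in M$ are distinct, then $\Hom(E,E')=\Ext^2(E,E')=0$. So off the
diagonal we are taking $c_{2n}$ of a twisted vector bundle of rank $2n-2$.
This is zero, hence $K=\lambda\Delta_M$ with $\lambda\in\Q$. Restriction to the
diagonal gives $c_{2n}(T_M)=\lambda c_{2n}(T_M)$. The Euler number of $M$ is
not zero, so $\lambda=1$.
\end{proof}

\begin{prop}\label{criterion}
Let $A,A'$ be algebras of dimension $2n$. Assume that
$\bv\in\CH(A\times S)$ and $\bv'\in\CH(A'\times S)$ have the same basic
integrals, and that $K(\bv,\bv)=\Delta_A$ and $K(\bv',\bv')=\Delta_{A'}$. Then
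$\Gamma:=K(\bv,\bv')$ is an isomorphism of algebras $A\to A'$, and
$\Gamma_*f(\bv)=f(\bv')$ for every descendent $f$.
\end{prop}
\begin{proof}
Consider a descendent whose coefficients $\alpha$ are allowed to live on
further factors $A$ and $A'$. By the projection formula, its integral over
$A$ at $\bv$ equals its integral over $A'$ at $\bv'$. We apply this to the
factor which is integrated out in a composition of correspondences. This
gives
$$K(\bv',\bv)\circ K(\bv,\bv')=K(\bv,\bv)\circ K(\bv,\bv)=\Delta_A.$$
The same holds in the other order, so $\Gamma$ is invertible. Similarly
$$\Gamma_*f(\bv)=\int_Af(\bv)K(\bv,\bv')=\int_{A'}f(\bv')K(\bv',\bv')=f(\bv').$$
In particular $\Gamma$ preserves the unit. Let $\delta^k_A$ be the small
diagonal in $A^{\otimes k}$, and $\bv'_{(i)}$ the class $\bv'$ on the $i$-th
factor of $A'^{\otimes k}$. Then
$$\Gamma^{\otimes k}_*\delta^k_A=\int_A\prod_{i=1}^kK(\bv,\bv'_{(i)})
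=\int_{A'}\prod_{i=1}^kK(\bv',\bv'_{(i)})=\delta^k_{A'}.$$
For $k=2$ this says that $\Gamma$ preserves the pairing. For $k=3$ it then
says that $\Gamma$ preserves the product.
\end{proof}

\section{The Hilbert scheme and the symmetric product}

\subsection*{Adding a point}
For any descendent $f$, put $\Phi_n(f):=\int_{S^{[n]}}f(\bv_n)$. Let
$$\bd:=\ch(\OO_\Delta)\sqrt{\td_S}=\Delta_*(1-c_2(S)/24).$$
This is a family of type $o$ over a second copy of $S$, and its restriction
to $x_0$ is $o$. Below $y$ and $z$ are variables of codimension one. On
families of rank one define
$$(Qf)(\bv):=\int_S\Res_y\,c_y(\<\bv,\bd\>)\,f(\bv-e^y\bd).$$
The last factor is a polynomial in $y$, so $Qf$ is again a descendent. It is
tautological if $f$ is. The following is the recursion of \cite{EGL}.

\begin{lem}\label{egl}
$\Phi_n(f)=\frac1{n!}(Q^nf)(\bv_0)$, where $\bv_0=1+o$ is viewed as a family
over a point.
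\end{lem}
\begin{proof}
Let $V=[V^0\to V^1]$ be a complex of vector bundles on $X$. In the bundle of
lines in $V^0$, consider the zero scheme $P$ of $\OO(-1)\to V^1$. Let
$[P]^{vir}$ be its localized top Chern class, $\pi:P\to X$ the projection and
$\zeta=c_1(\OO(1))$. By the definition of Segre classes, for every polynomial
$\theta$ we have
\begin{equation}\label{segre}
\pi_*\big(\theta(\zeta)\cap[P]^{vir}\big)=\Res_z\,\theta(z)\,c_z(-\ch V).
\end{equation}

Apply this to $V=\RHom(\II,\OO_\Delta)$ on $S^{[n]}\times S$, for which
$-\ch V=\<\bv_n,\bd\>$. Then $P$ is the nested Hilbert scheme $S^{[n,n+1]}$,
which has the expected dimension $2n+2$ (see \cite{EGL}). It maps to
$S^{[n+1]}$ with degree $n+1$, and the pullback of $\bv_{n+1}$ is
$\bv_n-e^\zeta\bd$. Therefore $(n+1)\Phi_{n+1}(f)=\Phi_n(Qf)$.
\end{proof}

\begin{cor}\label{taut}
$\Phi_n$ sends tautological descendents to the rings $R(S^k)$. It is
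invariant under the subgroup $O(\NS(S)_\Q)\times\{\pm1\}$ of $G$.
\end{cor}
\begin{proof}
The first claim is immediate. By the Lemma the basic integrals of $\bv_n$
are polynomials in diagonals and $c_2(S)$. So they are combinations of
exterior products of $\Delta$, $o$ and $1$. The given subgroup fixes these
three classes and preserves codimension.
\end{proof}

\subsection*{Removing a multiple point}

\begin{defn}
Let $v,w\in N_\Q$, with $w^2=0$ and $r:=-\<v,w\>$ a positive integer. For an
invariant descendent $f$ of type $v$, define an invariant descendent of type
$v-w$ by
$$(R_wf)(\bv):=(-1)^{r-1}\Res_z\,z^{r-1}\,c_z(-\<\bv^w,w\>)\,f(\bv^w+e^zw).$$
\end{defn}

This definition involves only the Mukai form. Hence for every functional
$\Phi$ of type $v-w$ and every $\gamma\in G$,
\begin{equation}\label{covariant}
\gamma(\Phi\circ R_w)=(\gamma\Phi)\circ R_{\gamma w}.
\end{equation}

\begin{prop}\label{remove}
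$\Phi_{n+r}\circ R_{ro}=\Phi_n$ for all $n\ge0$ and $r\ge1$.
\end{prop}
\begin{proof}
For a family $\bv$ of rank one put $Y(z):=c_z(-\<\bv,o\>)=z+\ldots$. For any
descendent $f$, let $D_0f:=f$ and
$$(D_rf)(\bv):=(-1)^{r-1}\Res_z\,z^{r-1}Y(z)^rf(\bv+re^zo)\qquad(r\ge1).$$
As $\bv_{n+r}$ is normalized, it suffices to show that
$\Phi_{n+r}(D_rf)=\Phi_n(f)$. We claim that
\begin{equation}\label{comm}
QD_r=D_rQ+rD_{r-1}\qquad(r\ge1).
\end{equation}

Let $o'$ be the class $o$ on the copy of $S$ which parametrizes $\bd$. Then
$\<\bd,o\>=\<o,\bd\>=-o'$. Newton's formulas give
$c_z(-re^\lambda o')=1+ro'/(z+\lambda)^2$, expanded in powers of $\lambda/z$. It
follows that both $(QD_rf)(\bv)$ and $(D_rQf)(\bv)$ are obtained by applying
$(-1)^{r-1}\int_S\Res_z\Res_y$ to
$$z^{r-1}\,Y(z)^r\,c_y(\<\bv,\bd\>)\Big(1+\frac{r\,o'}{(y-z)^2}\Big)
f(\bv+re^zo-e^y\bd).$$
For $QD_r$ the fraction is expanded in powers of $y/z$, and for $D_rQ$ in
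powers of $z/y$. Multiplying by $o'$ and integrating over $S$ is restriction
to $x_0$, which replaces $\bd$ by $o$. So we are led to the Laurent
polynomial
$$B(y,z):=Y(z)^r\,Y(y)^{-1}f\big(\bv+(re^z-e^y)o\big).$$
The two expansions of $(y-z)^{-2}$ differ by $\sum_{j\in\Z}jz^{j-1}y^{-j-1}$.
Therefore
$$(D_rQf-QD_rf)(\bv)=(-1)^{r-1}\,r\,\Res_z\,z^{r-1}(\partial_yB)(z,z).$$

If $r=1$, then $(\partial_yB)(z,z)$ is $-f(\bv)Y'(z)/Y(z)$ plus a polynomial
in $z$. Its residue is $-f(\bv)$, as required.

Let $r\ge2$. The last factor of $B$ is a polynomial in the expressions
$rz^j-y^j$. Hence $\partial_zB=-r\,\partial_yB$ along $y=z$, and
$$\frac d{dz}B(z,z)=(1-r)(\partial_yB)(z,z).$$
Integration by parts gives
$$\Res_z\,z^{r-1}(\partial_yB)(z,z)=\Res_z\,z^{r-2}B(z,z)=(-1)^{r}(D_{r-1}f)(\bv).$$
This proves (\ref{comm}).

By induction, (\ref{comm}) yields
$$Q^{n+r}D_r=\sum_{j=0}^r\binom{n+r}j\frac{r!}{(r-j)!}\,D_{r-j}\,Q^{n+r-j}.$$
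At $\bv_0$ we have $Y(z)=z$, so $(D_if')(\bv_0)=0$ for every $i\ge1$ and every
$f'$. Only the term $j=r$ remains, and we conclude by Lemma \ref{egl}.
\end{proof}

\subsection*{The orbifold motive}
For $g,h\in\symn$ let $O(g)$ and $O(g,h)$ be the sets of orbits in
$\{1,\ldots,n\}$ of the subgroups they generate, and let $l(g):=n-|O(g)|$.
Following \cite{FG}, we give the motive $\bigoplus_g\h(S^{O(g)})(-l(g))$ the
product
$$\alpha_g*\beta_h:=(-1)^{(l(g)+l(h)-l(gh))/2}\,
i_*\big(\alpha|_{S^{O(g,h)}}\cdot\beta|_{S^{O(g,h)}}\cdot c(g,h)\big)_{gh}.$$
Here $i:S^{O(g,h)}\to S^{O(gh)}$ is the inclusion, and
$$c(g,h):=\prod_{I\in O(g,h)}pr_I^*\,c_2(S)^{(|I|+2-|I/g|-|I/h|-|I/gh|)/2}.$$
The $\symn$-invariant part is denoted by $\h_{so}([S^n/\symn])$. Its degree
map is $\frac1{n!}\int_{S^n}$ on the summand $g=1$, and zero on the others. It
is an algebra of dimension $2n$, because the arguments of \cite{FG} apply to
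correspondences; see \cite{FTV}.

The next statement is the one of \cite{FT}. We include a proof, which does
not use the theory of universally defined cycles.

\begin{prop}\label{orb}
For $n\ge2$ there is an isomorphism of algebras
$\h_{so}([S^n/\symn])\to\h(S^{[n]})$ which induces $\Psi$ in cohomology.
\end{prop}
\begin{proof}
Let $\Sigma$ be the disjoint union of $b$ copies of $S$. By a \emph{universal
class} we mean a polynomial, independent of $b$, in the diagonals of
$\Sigma^k$, the pullbacks of $c_2(\Sigma)$ and the Euler number $24b$. Such
classes are stable under products, and under pullback and pushforward along
projections and diagonal embeddings.

A universal class which is homologically trivial for all $b$ is zero in the
Chow ring. Indeed, write it as a combination of polydiagonals, where each
block of the underlying partition of $\{1,\ldots,k\}$ carries either $1$ or
$c_2$. The coefficients are polynomials in $b$. Suppose that they are not all
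zero. Choose a partition which occurs and has no proper refinement which
occurs. For $b\ge k$, restrict to a component of $\Sigma^k$ on which two
indices use the same copy of $S$ exactly when they lie in the same block.
Only the terms of the chosen partition survive. They are linearly
independent in cohomology by the K\"unneth formula, a contradiction.

We now use three facts about $\Sigma$. First, Lemma \ref{egl} holds for
$\Sigma$ with $\bv_0=\sqrt{\td_\Sigma}$ and the same proof. So the basic
integrals of $\bv_n$ are universal.

Second, $\Psi$ is a ring isomorphism preserving the pairing also for
$\Sigma$, since both sides split according to the number of points on each
copy of $S$. It identifies the natural classes of the twisted sectors with
monomials in the Nakajima operators $p_j$. By \cite[\S4]{LQW}, the class
$\int_S\bv_n\cdot\alpha$ is, up to a constant term, a combination with
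coefficients independent of $n$ of the classes
$$\frac{p_1(1)^{n-|\lambda|}}{(n-|\lambda|)!}\,
p_{\lambda_1}\cdots p_{\lambda_k}\big(\Delta_*(c_2^{\,e}\alpha)\big)\mathbf 1,
\qquad e=0,1.$$
Here $\Delta$ is the small diagonal of $S^k$. The same formula holds for
$\Sigma$, because the structure sheaf of the universal subscheme is a direct
sum over the copies of $S$. So there is a universal class $\bv_{so}$ on
$\h_{so}([\Sigma^n/\symn])\times\Sigma$ which $\Psi$ maps to the cohomology
class of $\bv_n$.

Third, $K(\bv_n,\bv_n)$ is the cohomology class of the diagonal of
$\Sigma^{[n]}$. Indeed, on $S^{[a]}\times S^{[a']}$ the class
$c_j(-\RHom(\II,\II'))$ vanishes for $j>a+a'$. For $j=a+a'$ it is the
diagonal if $a=a'$, and zero otherwise. This is the theorem of Carlsson and
Okounkov \cite{CO} for the trivial line bundle and $K_S=0$; for the vanishing
see also \cite{GT}. The claim follows by the Whitney formula.

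Consequently the equality $K(\bv_{so},\bv_{so})=\Delta_{\h_{so}}$, and the
equality of the basic integrals of $\bv_{so}$ and $\bv_n$, hold in cohomology
for all $b$. These are identities between universal classes, so they hold in
the Chow ring. Take $b=1$, and apply Lemma \ref{diag} and Proposition
\ref{criterion}. The cohomology class of the resulting isomorphism
$K(\bv_{so},\bv_n)$ is $(\Psi^{-1}\otimes1)\Delta_{S^{[n]}}$, so it induces
$\Psi$.
\end{proof}

\section{Relations between moduli spaces}

\subsection*{Change of the stability condition}

\begin{prop}\label{wall}
The functional of $M_\sigma(v)$ does not depend on the generic stability
condition $\sigma\in\Stab(S)$.
\end{prop}
\begin{proof}
The walls are locally finite, so it is enough to compare the moduli spaces
$M^+$ and $M^-$ on the two sides of one wall. In the appendix we construct a
derived stack $\mathfrak X$, with a universal complex $\EE$, which contains
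$\mathbb G_m$-gerbes over $M^\pm$ as open substacks. Call a perfect complex $F$
on $\mathfrak X\times S^k$ untwisted if the scalar automorphisms act trivially
on it. Such a complex descends to $M^\pm\times S^k$. By Proposition B, the two
direct images have the same class in $K_0(S^k)$.

Let $\mathcal A\subset\CH((M^+\sqcup M^-)\times S^k)$ be the span of the Chern
characters of all untwisted $F$. By Riemann--Roch,
$$\int_{M^+}x\cdot\td_{M^+}=\int_{M^-}x\cdot\td_{M^-}
\qquad\hbox{for all }x\in\mathcal A.$$
The space $\mathcal A$ is a subring containing $\CH(S^k)$. Adams operations
are integral combinations of Schur functors, and these preserve untwisted
perfect complexes. So $\mathcal A$ is graded. It contains the Chern
character of $\RHom(\EE,\EE)$, hence also $\td_{M^\pm}^{-1}$. It contains the
Chern character of (\ref{adams}) for each factor $S$, hence all components
of $pr_i^*\bv^u_{M^\pm}$. Therefore $\bv^u_{M^+}$ and $\bv^u_{M^-}$ have the
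same basic integrals.
\end{proof}

We denote this functional by $\Phi_v$. In particular $\Phi_{v_n}=\Phi_n$ on
invariant descendents.

We need two facts from \cite[\S7]{Ha}. The shift, the tensor product with a
line bundle and the spherical twist by $\OO_S$ preserve $\Stab(S)$. Moreover,
every orientation preserving Hodge isometry of the full Mukai lattice is
induced by an autoequivalence which preserves $\Stab(S)$.

The first three functors act on $\CH(X\times S)$ by $-1$, by multiplication
with $e^D$, and by $x\mapsto x+\<1+o,x\>(1+o)$. All of these are elements of
$G$; for $e^D$ this holds because $\tau$ is annihilated by divisors and by
$o$. We call the elements of the subgroup they generate \emph{elementary}. One
such element acts on $N$ by
$$\iota(r,\ell,s)=(s,-\ell,r).$$
An autoequivalence identifies moduli spaces together with their universal
complexes. So Proposition \ref{wall} has the following consequence.

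\begin{cor}\label{elementary}
If $\gamma$ is elementary, then $\gamma\Phi_v=\Phi_{\gamma v}$.
\end{cor}

\subsection*{Hecke modifications}

\begin{prop}\label{hecke}
Let $v=(r,\ell,s)$ with $r>0$ and $v^2>0$. Assume that $(r,\ell)$ is primitive
in $\Z\oplus\NS(S)$. Then $\Phi_v=\Phi_{v-o}\circ R_o$.
\end{prop}
\begin{proof}
Choose a polarization which is generic for $v$ and $v-o$. Since $(r,\ell)$ is
primitive, slope semistable sheaves of these two types are slope stable. Let
$M$ and $M'$ be the two moduli spaces. Let $P$ be the moduli space of exact
sequences
$$0\to F\to E\to\OO_{x_0}\to0,\qquad E\in M,\quad F\in M',$$
with projections $\pi$ and $\pi'$.

Every nonzero map $E\to\OO_{x_0}$ is surjective, with slope stable kernel.
Every nonsplit extension of $\OO_{x_0}$ by $F$ is torsion free and slope
stable. These constructions preserve flat families and are inverse to each
other. So $P$ is the scheme of lines in $\Hom(E,\OO_{x_0})$ over $M$, and also
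the scheme of lines in $\Ext^1(\OO_{x_0},F)$ over $M'$. The universal sheaves
have locally free resolutions of length one. Hence $\RHom(E,\OO_{x_0})$ and
$\RHom(\OO_{x_0},F)[1]$ are two-term complexes. As in (\ref{segre}), they
present $P$ in two ways as the zero scheme of a section of a vector bundle on
a smooth variety. In the twisted case this variety is a Brauer--Severi
scheme.

The two presentations give the same class $[P]^{vir}$. Indeed, for a section
of a bundle $W$ on a smooth variety $Z$, this class is the part of the
expected dimension of
$$c(W-T_Z)\cap\big(c(T_Z)\cap s(P,Z)\big).$$
The class in brackets depends only on the scheme $P$
(\cite[Ex.~4.2.6]{F}; see \cite{Si}). So it suffices to compare the two
classes $T_Z-W$ in $K^0(P)$. Write the universal sequence as
$0\to F\to E\to C\to0$, with $C=L\boxtimes\OO_{x_0}$. The two classes are
$$1-\RHom(E,E)+\RHom(E,C)\quad\hbox{and}\quad1-\RHom(F,F)-\RHom(C,F).$$
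Both are equal to $1-\RHom(E,F)$.

Since $\<o,o\>=0$, a single twist normalizes both $E$ and $F$ with respect to
$o$. Let $\xi$ be the first Chern class of $L$ after this twist. Then
$$\pi^*\bv_M^o=\pi'^*\bv_{M'}^o+e^\xi o.$$
The hyperplane class is $\xi$ in the first presentation and $-\xi$ in the
second. Formula (\ref{segre}) gives $\pi_*(\xi^{r-1}\cap[P]^{vir})=[M]$. By
Serre duality, $\RHom(\OO_{x_0},F)$ and $\RHom(F,\OO_{x_0})$ are dual classes
of rank $r$. So (\ref{segre}) and the substitution $z\mapsto-z$ give
$$\pi'_*\big(\theta(\xi)\cap[P]^{vir}\big)
=(-1)^{r-1}\Res_z\,\theta(z)\,c_z(-\<\bv^o_{M'},o\>).$$
Now integrate $\xi^{r-1}f(\pi^*\bv_M^o)$ over $[P]^{vir}$. Using $\pi$ we get
$\Phi_v(f)$, and using $\pi'$ we get $\Phi_{v-o}(R_of)$.
\end{proof}

\subsection*{Symmetries of the Hilbert scheme}
Let $\rho$ be the Picard rank of $S$. For $m\ge2$ let
$\Lambda_m:=v_m^\perp\subset N$. This lattice has signature $(1,\rho)$. We view
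$O(\Lambda_{m,\Q})$ as the stabilizer of $v_m$ in $O(N_\Q)$. Infinitesimal
symmetries of the following kind were obtained, by computing with Nakajima
operators, in \cite{NOY}.

\begin{prop}\label{symm}
Assume that $\rho\ge2$, or that $\NS(S)=\Z H$ with $H^2=2t$ and $t(m-1)$ is
not a square. Then $\gamma\Phi_m=\Phi_m$ on invariant descendents, for all
$\gamma\in SO(\Lambda_{m,\Q})$.
\end{prop}
\begin{proof}
Let $\bv$ be the normalization of $\bv_m$ with respect to $v_m$, and let
$\bv^{(j)}$ be its part of weight $j$. Put
$$J(j_1,\ldots,j_k):=\int_{S^{[m]}}\prod_ipr_i^*\bv^{(j_i)}.$$
We must show that $\gamma^{\otimes k}$ fixes all these classes. This is a
Zariski closed condition on $\gamma$. By Corollary \ref{taut} the classes $J$
lie in $R(S^k)$. By Remark \ref{weights} they therefore vanish unless
$\sum j_i=2m$.

Suppose first that $\gamma\in SO(\Lambda_m)$ acts trivially on the discriminant
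group and preserves each half of the positive cone. Extended by the identity
on $\Lambda_m^\perp$, it is an orientation preserving Hodge isometry of the
full Mukai lattice. So it is induced by an autoequivalence which preserves
$\Stab(S)$. Let $\phi\in\CH(S^2)$ be the Mukai vector of its kernel. By Remark
\ref{weights},
$$\phi=(\gamma\oplus\phi_0)+\hbox{terms of positive weight},
\qquad\phi_0\in\CH^2(S^2)^{tr}.$$
The inverse of $\phi$ is the transpose of $\phi^\vee$. Taking parts of weight
$0$, we get $(\phi_0\otimes\phi_0)\tau=\phi_0\circ{}^t\phi_0=\tau$.

The family $\phi\bv$ belongs to a moduli space of type $v_m$. It is still
normalized, since the terms of positive weight map $v_m$ into the
transcendental summand. By Proposition \ref{wall} it has the same integrals
$J$ as $\bv$. Expand one of these with $\sum j_i=2m$. A term involving a part
of $\phi$ of positive weight is the image of a class $J$ with $\sum j_i<2m$,
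so it is zero. Hence $(\gamma\oplus\phi_0)^{\otimes k}J=J$. But $J$ is a
combination of exterior products of $\tau$ and elements of $N$. On these,
$\gamma\oplus\phi_0$ acts in the same way as $\gamma$. Thus
$\gamma^{\otimes k}J=J$.

The elements $\gamma$ just considered form a subgroup of finite index in
$SO(\Lambda_m)$. This subgroup is Zariski dense in $SO(\Lambda_{m,\C})$. For
$\rho\ge2$ this is Borel's density theorem \cite{Bo}. For $\rho=1$ we have
$\Lambda_m=\<2t\>\oplus\<2-2m\>$, which is indefinite and anisotropic by
assumption. So $SO(\Lambda_m)$ is infinite by Pell's equation, while
$SO(\Lambda_{m,\C})\simeq\C^*$.
\end{proof}

\section{The motive of a moduli space}

\subsection*{Comparison of the functionals}

\begin{thm}\label{universal}
Let $v\in N$ be primitive with $v^2=2n-2>0$. If $\gamma\in O(N_\Q)$ satisfies
$\gamma v=v_n$, then $\gamma\Phi_v=\Phi_n$.
\end{thm}
\begin{proof}
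We first construct one such $\gamma$. By Corollary \ref{taut} it suffices to
find it in $G$. By Corollary \ref{elementary} we may change $v$ by elementary
isometries.

\emph{Step 1: choice of $v$.} Write $v=(r,\ell,s)$. If $r=0$, multiply by
some $e^D$ to get $s\ne0$, and apply $\iota$. After a change of sign we may
thus assume that $r>0$.

Let $e^Dv=(r,\ell+rD,s_D)$. Suppose that a prime $q$ divides both $\ell+rD$
and $s_D$. Then $q$ divides $v^2/2$, and $q$ does not divide $r$ because $v$
is primitive. There are finitely many primes with these two properties. By
the Chinese remainder theorem we can choose $D$ such that none of them
divides $\ell+rD$. We can also take $D$ so positive that $s_D>0$.

Replace $v$ by $\iota e^Dv$, and write again $v=(r,\ell,s)$. Now $r>0$ and
$(r,\ell)$ is primitive. These properties are preserved when we multiply by
$e^{D'}$. Taking for $D'$ a large multiple of an ample class, we achieve
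$s>1$. If $\NS(S)=\Z H$ with $H^2=2t$, we also achieve $\ell=dH$ with
\begin{equation}\label{nonsquare}
(dt-1)^2<(dt)^2-rt<(dt)^2.
\end{equation}

\emph{Step 2: passage to rank one.} Put $v':=v-(s-1)o=(r,\ell,1)$ and
$m:=n+r(s-1)$, so that $v'^2=2m-2$. Proposition \ref{hecke}, applied $s-1$
times, gives
\begin{equation}\label{iterate}
\Phi_v=\Phi_{v'}\circ R_o^{\,s-1}.
\end{equation}
The elementary isometry $\gamma_1:=e^\ell\iota$ maps $v'$ to $v_m$. Hence
$\gamma_1\Phi_{v'}=\Phi_m$.

The vectors $\gamma_1o$ and $ro$ are both isotropic, and both have pairing
$-r$ with $v_m$. So their projections to $\Lambda_{m,\Q}$ have the same nonzero
square. By Witt's theorem there is $\gamma_2\in O(\Lambda_{m,\Q})$ with
$\gamma_2\gamma_1o=ro$. Since $\Lambda_m$ has rank at least two, we can compose
with a reflection to get $\gamma_2\in SO(\Lambda_{m,\Q})$. If $\rho=1$, then
$t(m-1)=(dt)^2-rt$ is not a square, by (\ref{nonsquare}). Thus Proposition
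\ref{symm} applies in all cases.

For $\gamma:=\gamma_2\gamma_1$ we now have
$$\gamma\Phi_{v'}=\Phi_m,\qquad\gamma o=ro,\qquad\gamma v=v_m+(s-1)ro=v_n.$$
By (\ref{iterate}), (\ref{covariant}) and Proposition \ref{remove},
$$\gamma\Phi_v=\Phi_m\circ R_{ro}^{\,s-1}=\Phi_n.$$

\emph{Step 3: all isometries.} It remains to show that $\Phi_n$ is fixed by
all of $O(\Lambda_{n,\Q})$. Its stabilizer is Zariski closed, as in the proof
of Proposition \ref{symm}. By Corollary \ref{taut} it contains the reflection
in an ample class. For $\rho\ge2$ we are done by Proposition \ref{symm}.

For $\rho=1$ it is enough to show that the stabilizer is infinite. Apply Steps
1 and 2 to $v=v_n$ with $D=kH$, where $k$ is large and prime to $n-1$. We get
an element of the stabilizer which maps the line through $e^{-kH}(1,0,0)$ to
the line through $o$. These lines are distinct for distinct $k$.
\end{proof}

\subsection*{The isomorphism}

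\begin{thm}\label{main}
Let $S$ be a projective $K3$ surface and $v\in N$ a primitive vector with
$v^2=2n-2>0$. Let $M=M_\sigma(v)$ for a $v$-generic $\sigma\in\Stab(S)$. Then
there are isomorphisms of algebras in rational Chow motives
$$\h_{so}([S^n/\symn])\longrightarrow\h(S^{[n]})\longrightarrow\h(M),$$
compatible with the duality pairings. The first one induces $\Psi$ in
cohomology. For the second one we can take
$$\Gamma=c_{2n}\big(\<\bv_n,(\gamma\bv_M)^o\>\big)\in\CH^{2n}(S^{[n]}\times M),$$
where $\gamma\in O(N_\Q)$ is any isometry with $\gamma v=v_n$. It maps $\bv_n$
to $(\gamma\bv_M)^o$, and $c_i(T_{S^{[n]}})$ to $c_i(T_M)$ for all $i$.
\end{thm}
\begin{proof}
The first isomorphism is Proposition \ref{orb}. An isometry $\gamma$ exists by
Witt's theorem. By Theorem \ref{universal} the families $\bv_n$ and
$(\gamma\bv_M)^o$ have the same basic integrals. Both satisfy the formula of
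Lemma \ref{diag}, because $\gamma$ preserves the Mukai form. So Proposition
\ref{criterion} applies. The statement on Chern classes follows from
$\ch(T_M)=2+\<\bv_M,\bv_M\>$.
\end{proof}

By \cite[Thm.~1.2]{BM2}, every projective hyperk\"ahler manifold birational
to such an $M$ is again of this form. The Theorem therefore applies to it.

\begin{cor}
Let $M$ be as in Theorem \ref{main}.
\begin{enumerate}
\item The graded ring $\CH^*(M)$ is isomorphic to
$\big(\bigoplus_g\CH^{*-l(g)}(S^{O(g)})\big)^{\symn}$ with the product $*$. In
particular it depends only on $S$ and $\dim M$.
\item $M$ has a multiplicative Chow--K\"unneth decomposition.
\item The cycle class map is injective on the subalgebra of $\CH^*(M)$
generated by divisors, as conjectured by Beauville \cite{Be}.
\item The integral over $M$ of every tautological descendent of $\bv_M^u$ lies
in the Beauville--Voisin ring $R(S^k)$.
\end{enumerate}
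\end{cor}
\begin{proof}
Part (1) is immediate. The properties (2) and (3) are preserved by
isomorphisms of algebras. For $S^{[n]}$, (2) is proved in \cite{V} and
\cite{NOY}, and (3) in \cite{MN}. Part (4) follows from Theorem
\ref{universal} and Corollary \ref{taut}.
\end{proof}

A statement of the kind of (4) was conjectured in \cite{BFMS}.

\begin{rem}\label{limits}
One would like a similar description for every projective deformation of
$S^{[n]}$. Our proof ends at a Mukai vector of rank one, and so it uses a
hyperbolic plane in the algebraic Mukai lattice. For twisted $K3$ surfaces,
and for general deformations of $S^{[n]}$, such a plane need not exist. We
make no claim in those cases.
\end{rem}

\section*{Appendix}

We prove the statement used in Proposition \ref{wall}. The idea is familiar
from reduced curve counting: a wall-crossing term carries an additional
trivial obstruction, and this forces it to vanish. Throughout, $T$ is a smooth
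projective variety and $p$ denotes the projection to $T$.

We use the virtual non-abelian localization theorem of Halpern-Leistner
(\cite[\S5]{HL2}, \cite{HL4}). It is obtained by filtering the local
cohomology along the strata, and we apply it over the base $T$.

\begin{thmA}
Let $\mathfrak X$ be a quasi-smooth derived algebraic stack of finite type
with affine diagonal, with a $\Theta$-stratification. Assume that the open
stratum $\mathfrak X^{ss}$ and the centres $\mathfrak Z_\alpha$ of the other
strata have proper good moduli spaces. Let $F$ be a perfect complex on
$\mathfrak X\times T$. Then $Rp_*F$ is perfect, and in $K_0(T)$
$$[Rp_*F]=[Rp_*(F|_{\mathfrak X^{ss}\times T})]
+\sum_\alpha\sum_{i\ge0}[Rp_*(F|_{\mathfrak Z_\alpha\times T}\otimes E_{\alpha,i})].$$
Here the $E_{\alpha,i}$ are perfect complexes on $\mathfrak Z_\alpha$, namely the
terms of the inverse Euler class of the virtual normal bundle. Only finitely
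many summands are nonzero.
\end{thmA}

Let $\sigma_0$ lie on a wall for $v$, and let $\sigma^\pm$ be generic stability
conditions close to $\sigma_0$ on its two sides. If the central charge of $v$
is normalized to be $\sqrt{-1}$, the walls are given by rational linear
equations. So we may assume that all three central charges are rational.

Let $\mathfrak M$ be the derived stack of $\sigma_0$-semistable objects of class
$v$ and fixed phase. It is of finite type \cite{T}. Its tangent complex at $E$
is $\RHom(E,E)[1]$, so it is quasi-smooth. The Harder--Narasimhan filtrations
for $\sigma^\pm$ define two $\Theta$-stratifications of $\mathfrak M$
(\cite[\S6]{HL1}, \cite[\S4]{HL3}). The centre of an unstable stratum is a
product $\mathfrak M_1\times\cdots\times\mathfrak M_l$ of stacks of nonzero
$\sigma^\pm$-semistable objects, with $l\ge2$. These stacks have proper good
moduli spaces \cite[\S7]{AHH}.

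Let $\mathbb D:=\operatorname{Spec}\C[\epsilon]$, with $\epsilon$ in
cohomological degree $-1$. By \cite{STV}, the derived Picard stack of $S$ is
the product of its truncation with $\mathbb D$. So the determinant gives a
morphism $\mathfrak M\to\mathbb D$. On obstruction spaces this morphism induces
the trace $\Ext^2(E,E)\to H^2(\OO_S)$, again by \cite{STV}. The trace is dual to
the inclusion of the scalars, hence surjective for $E\ne0$. Therefore
$$\mathfrak X:=\mathfrak M\times_{\mathbb D}\operatorname{Spec}\C$$
is quasi-smooth. It has the same truncation as $\mathfrak M$, and so it
inherits both stratifications \cite[\S1]{HL3}. Its obstruction space vanishes
at simple objects. Hence its two open strata are the usual smooth
$\mathbb G_m$-gerbes $\mathfrak X^\pm$ over $M^\pm$.

\begin{propB}
For every perfect complex $F$ on $\mathfrak X\times T$, the complexes
$Rp_*(F|_{\mathfrak X^+\times T})$ and $Rp_*(F|_{\mathfrak X^-\times T})$ have the
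same class in $K_0(T)$.
\end{propB}
\begin{proof}
We show that both classes are equal to $[Rp_*F]$. Let $\mathfrak Z$ be the
centre of an unstable stratum of $\mathfrak X$. By Theorem A it is enough to
prove that $[Rp_*F']=0$ for every perfect complex $F'$ on
$\mathfrak Z\times T$.

We have
$\mathfrak Z=(\mathfrak M_1\times\cdots\times\mathfrak M_l)
\times_{\mathbb D}\operatorname{Spec}\C$.
Its obstruction space at $(E_1,\ldots,E_l)$ is the kernel of the sum of the
traces on $\bigoplus_i\Ext^2(E_i,E_i)$. The determinant of $E_1$ gives a further
morphism $\mathfrak Z\to\mathbb D$. Since $l\ge2$, it is still surjective on
obstruction spaces. Its fibre $j:\mathfrak Z'\to\mathfrak Z$ is therefore
quasi-smooth, with the same truncation as $\mathfrak Z$. In particular
$j_*\OO_{\mathfrak Z'}$ is bounded and coherent. As the good moduli space is
proper, $C:=Rp_*(F'\otimes j_*\OO_{\mathfrak Z'})$ is a bounded coherent complex
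on $T$.

Now pull back the triangle $\C[1]\to\C[\epsilon]\to\C$ from $\mathbb D$ to
$\mathfrak Z$, tensor it with $F'$ and apply $Rp_*$. We get a triangle
$C[1]\to Rp_*F'\to C$. Hence $[Rp_*F']=[C]-[C]=0$.
\end{proof}

\begin{thebibliography}{BFMS}

\bibitem[AHH]{AHH} J.~Alper, D.~Halpern-Leistner, J.~Heinloth, {\em Existence
of moduli spaces for algebraic stacks}, Invent. Math. 234 (2023).

\bibitem[BFMS]{BFMS} I.~Barros, L.~Flapan, A.~Marian, R.~Silversmith, {\em On
product identities and the Chow rings of holomorphic symplectic varieties},
Selecta Math. 28 (2022).

\bibitem[BM1]{BM1} A.~Bayer, E.~Macr\`\i, {\em Projectivity and birational
geometry of Bridgeland moduli spaces}, J. Amer. Math. Soc. 27 (2014).

\bibitem[BM2]{BM2} A.~Bayer, E.~Macr\`\i, {\em MMP for moduli of sheaves on K3s
via wall-crossing: nef and movable cones, Lagrangian fibrations}, Invent.
Math. 198 (2014).

\bibitem[Be]{Be} A.~Beauville, {\em On the splitting of the Bloch--Beilinson
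filtration}, Algebraic cycles and motives, vol.~2, Cambridge Univ. Press, 2007.

\bibitem[BV]{BV} A.~Beauville, C.~Voisin, {\em On the Chow ring of a K3
surface}, J. Algebraic Geom. 13 (2004).

\bibitem[Bo]{Bo} A.~Borel, {\em Density and maximality of arithmetic
subgroups}, J. Reine Angew. Math. 224 (1966).

\bibitem[Br]{Br} T.~Bridgeland, {\em Stability conditions on K3 surfaces}, Duke
Math. J. 141 (2008).

\bibitem[B\"u]{Bu} T.-H.~B\"ulles, {\em Motives of moduli spaces on K3 surfaces
and of special cubic fourfolds}, Manuscripta Math. 161 (2020).

\bibitem[CO]{CO} E.~Carlsson, A.~Okounkov, {\em Exts and vertex operators},
Duke Math. J. 161 (2012).

\bibitem[CR]{CR} W.~Chen, Y.~Ruan, {\em A new cohomology theory of orbifold},
Comm. Math. Phys. 248 (2004).

\bibitem[EGL]{EGL} G.~Ellingsrud, L.~G\"ottsche, M.~Lehn, {\em On the cobordism
class of the Hilbert scheme of a surface}, J. Algebraic Geom. 10 (2001).

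\bibitem[FG]{FG} B.~Fantechi, L.~G\"ottsche, {\em Orbifold cohomology for global
quotients}, Duke Math. J. 117 (2003); math.AG/0104207.

\bibitem[FT]{FT} L.~Fu, Z.~Tian, {\em Motivic hyperk\"ahler resolution
conjecture II: Hilbert schemes of K3 surfaces}, preprint.

\bibitem[FTV]{FTV} L.~Fu, Z.~Tian, C.~Vial, {\em Motivic hyper-K\"ahler
resolution conjecture I: generalized Kummer varieties}, Geom. Topol. 23 (2019).

\bibitem[FV]{FV} L.~Fu, C.~Vial, {\em A motivic global Torelli theorem for
isogenous K3 surfaces}, Adv. Math. 383 (2021).

\bibitem[F]{F} W.~Fulton, {\em Intersection theory}, second edition, Springer,
1998.

\bibitem[GT]{GT} A.~Gholampour, R.~P.~Thomas, {\em Degeneracy loci, virtual
cycles and nested Hilbert schemes I}, Tunisian J. Math. 2 (2020).

\bibitem[HL1]{HL1} D.~Halpern-Leistner, {\em On the structure of instability in
moduli theory}, arXiv:1411.0627.

\bibitem[HL2]{HL2} D.~Halpern-Leistner, {\em Remarks on $\Theta$-stratifications
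and derived categories}, arXiv:1502.03083.

\bibitem[HL3]{HL3} D.~Halpern-Leistner, {\em Derived $\Theta$-stratifications and
the $D$-equivalence conjecture}, arXiv:2010.01127.

\bibitem[HL4]{HL4} D.~Halpern-Leistner, {\em A categorical perspective on
non-abelian localization}, preprint, 2025.

\bibitem[Ha]{Ha} H.~Hartmann, {\em Cusps of the K\"ahler moduli space and
stability conditions on K3 surfaces}, Math. Ann. 354 (2012).

\bibitem[Hu]{Hu} D.~Huybrechts, {\em Motives of derived equivalent K3surfaces}, Abh. Math. Semin. Univ. Hambg. 88 (2018).

\bibitem[LS]{LS} M.~Lehn, C.~Sorger, {\em The cup product of Hilbert schemes
for K3 surfaces}, Invent. Math. 152 (2003).

\bibitem[LQ]{LQ} W.-P.~Li, Z.~Qin, {\em The cohomological crepant resolution
conjecture for the Hilbert--Chow morphisms}, J. Differential Geom. 104 (2016).

\bibitem[LQW]{LQW} W.-P.~Li, Z.~Qin, W.~Wang, {\em Hilbert schemes and
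$\mathcal W$ algebras}, Int. Math. Res. Not. 2002, no.~27.

\bibitem[MZ]{MZ} A.~Marian, X.~Zhao, {\em On the group of zero-cycles of
holomorphic symplectic varieties}, \'Epijournal G\'eom. Alg\'ebrique 4 (2020).

\bibitem[M1]{M1} E.~Markman, {\em Generators of the cohomology ring of moduli
spaces of sheaves on symplectic surfaces}, J. Reine Angew. Math. 544 (2002).

\bibitem[M2]{M2} E.~Markman, {\em On the monodromy of moduli spaces of sheaves
on K3 surfaces}, J. Algebraic Geom. 17 (2008).

\bibitem[MN]{MN} D.~Maulik, A.~Negu\c t, {\em Lehn's formula in Chow and
conjectures of Beauville and Voisin}, J. Inst. Math. Jussieu 21 (2022).

\bibitem[MSY]{MSY} D.~Maulik, J.~Shen, Q.~Yin, {\em On the Orlov conjecture for
hyper-K\"ahler varieties via hyperholomorphic bundles}, preprint, 2026.

\bibitem[Ng]{Ng} A.~Negu\c t, {\em Shuffle algebras associated to surfaces},
Selecta Math. 25 (2019).

\bibitem[NOY]{NOY} A.~Negu\c t, G.~Oberdieck, Q.~Yin, {\em Motivic decompositions
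for the Hilbert scheme of points of a K3 surface}, J. Reine Angew. Math. 778
(2021).

\bibitem[Ne]{Ne} D.~Nesterov, {\em On the Hilbert--Chow crepant resolution
conjecture}, arXiv:2601.03036.

\bibitem[O]{O} G.~Oberdieck, {\em Universality of descendent integrals over
moduli spaces of stable sheaves on K3 surfaces}, SIGMA 18 (2022).

\bibitem[R]{R} U.~Rie\ss, {\em On the Chow ring of birational irreducible
symplectic varieties}, Manuscripta Math. 145 (2014).

\bibitem[STV]{STV} T.~Sch\"urg, B.~To\"en, G.~Vezzosi, {\em Derived algebraic
geometry, determinants of perfect complexes, and applications to obstruction
theories for maps and complexes}, J. Reine Angew. Math. 702 (2015).

\bibitem[Si]{Si} B.~Siebert, {\em Virtual fundamental classes, global normal
cones and Fulton's canonical classes}, Frobenius manifolds, Vieweg, 2004.

\bibitem[T]{T} Y.~Toda, {\em Moduli stacks and invariants of semistable objects
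on K3 surfaces}, Adv. Math. 217 (2008).

\bibitem[U]{U} B.~Uribe, {\em Orbifold cohomology of the symmetric product},
Comm. Anal. Geom. 13 (2005).

\bibitem[V]{V} C.~Vial, {\em On the motive of some hyperK\"ahler varieties},
J. Reine Angew. Math. 725 (2017).

\bibitem[Y]{Y} K.~Yoshioka, {\em Moduli spaces of stable sheaves on abelian
surfaces}, Math. Ann. 321 (2001).

\end{thebibliography}
\end{document}
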